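\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem*{thmCL}{Theorem (Carlotto and Li \cite{CL})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\dev}{\mathcal{D}}
\newcommand{\Sp}{\mathrm{Sp}(1)}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vol}{\operatorname{vol}}

\title{Flat models of compact Riemannian three-manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every boundary component of a compact orientable three-manifold with nonnegative scalar curvature and mean convex boundary also bounds a canonical flat handlebody. The two boundaries are conformal, and their mean curvature half-densities differ by a constant factor $\lambda\geq1$, which equals one exactly when the manifold is flat. This is a converse, in dimension three, to a rigidity theorem of Raulot \cite{Ra}. It also shows that, for every metric on the two-sphere, the first Dirac eigenvalue has multiplicity two and its eigenspinors have no zeros.
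\end{abstract}


\section{Introduction}

The boundary versions of the positive mass theorem compare a compact manifold of nonnegative scalar curvature with a model that has the same boundary. For Miao \cite{Mi} and for Shi and Tam \cite{ST}, the model is a Euclidean domain. Following Witten \cite{Wi} and Hijazi, Montiel and Zhang \cite{HMZ}, Raulot \cite{Ra} showed that a single boundary spinor can play this role. If a compact spin $n$-manifold has nonnegative scalar curvature and boundary mean curvature $H\geq H_0\geq0$, with $H_0\not\equiv0$, then every solution of
\begin{equation}\label{de}
\bD\Phi=\frac{n-1}{2}H_0\Phi
\end{equation}
on the boundary extends to a parallel spinor. This gives a scalar curvature form of the conjecture of Schroeder and Strake \cite{SS}, whose simply connected case had been proved by Hang and Wang \cite{HW}. Hijazi and Montiel \cite{HM} later expressed the result as a lower bound for the first Dirac eigenvalue of the metric $H^2\sigma$, where $\sigma$ is the boundary metric.\\

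These theorems do not say whether a model exists. In dimension three, the solution of Weyl's problem \cite{Ni} provides one when the boundary is a sphere of positive Gauss curvature. It says nothing about other spheres or about higher genus. Recent work removes the spin assumption for convex models \cite{WWXZ}, and bounds the total mean curvature for general boundaries \cite{Ba,FHH}, but does not produce a model.\\

In this paper we show that in dimension three there is always a model, provided one prescribes $H^2\sigma$ instead of $\sigma$. \emph{Let $(M^3,g)$ be compact, connected and orientable, with nonnegative scalar curvature and $H>0$. Then each boundary component bounds a flat handlebody, with the same compressible loops as $M$, whose boundary data $(\sigma_0,H_0)$ satisfy $H_0>0$ and}
\begin{equation}\label{model}
H_0^2\sigma_0=\lambda^2H^2\sigma
\end{equation}
\emph{for a constant $\lambda\geq1$. The flat handlebody is unique up to scale, and $\lambda=1$ if and only if $g$ is flat} (Theorem~\ref{main}). Nothing is assumed about the genus or the Gauss curvature. On the sphere and the torus, every metric is a constant multiple of $H_0^2\sigma_0$ for some flat model (Theorem~\ref{flat}).\\

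As a consequence, a metric on $\mathbb S^2$ has the form $H^2\sigma$ for a fill-in with nonnegative scalar curvature if and only if its first Dirac eigenvalue is at least $1$. The obstruction of \cite{Ra,HM} is therefore the only one. We also obtain a Courant-type theorem for the Dirac operator of $\mathbb S^2$ and a global parametrization of mean convex Alexandrov immersed spheres. Finally, we extend the Euclidean case of the geometric rigidity theorem of \cite{Ra}, in dimension three, to immersions of any codimension and with no compatibility of spin structures.\\

It is well known that solutions of (\ref{de}) on a surface define conformal immersions with prescribed mean curvature half-density \cite{Fr,KPP,Ka,Am}. In general these immersions have periods and branch points, and they bound nothing. Branch points also occur in Anderson's work on prescribing the conformal class and the function $H$ \cite{An}, and the idea of deforming a surface together with a flat handlebody with holonomy appears in \cite{An2}. The new point here is that the \emph{lowest} eigenspinor has none of these defects. Minimizing the eigenvalue over flat connections removes the periods along compressible loops, and Reilly's formula excludes branch points. A continuity argument then produces the handlebody. In genus at least two, this last step relies on a theorem of Carlotto and Li \cite{CL}.


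\section{Geometric Preliminaries}

Let $(M^3,g)$ be a compact connected oriented Riemannian manifold with nonempty smooth boundary and scalar curvature $R$. We write $\sigma$ for the induced metric, $\nu$ for the inward unit normal, $A=-\nabla\nu$ and $H=\frac12\operatorname{tr}A$. \emph{Mean convex} always means $H>0$. In that case we call
\[
\m_g:=H^2\sigma
\]
the \emph{mean curvature metric} of the boundary. It does not change when $g$ is rescaled. It carries the same information as the conformal class of $\sigma$ together with the half-density $H\,ds_\sigma^{1/2}$. Convergence of metrics and of maps is meant in $C^\infty$, locally so on noncompact manifolds.

Suppose that $g$ is flat and mean convex, and let $u$ be the harmonic extension of a function $f$ on $\partial M$. Reilly's formula \cite{Re} reads
\[
\int_M|\nabla^2u|^2dv+\int_{\partial M}\big(A(\nabla f,\nabla f)-2u_\nu\Delta f+2Hu_\nu^2\big)ds=0 .
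\]
Completing the square gives
\begin{equation}\label{reilly}
\int_M|\nabla^2u|^2dv+\int_{\partial M}A(\nabla f,\nabla f)\,ds\leq\int_{\partial M}\frac{(\Delta f)^2}{2H}\,ds .
\end{equation}

We describe spinors by quaternions. Fix a spin structure on $M$. In a spin frame, a spinor is an element of $\HH$, and a tangent vector is an imaginary quaternion acting by left multiplication. For two spinors $\psi,\varphi$, the quaternion $\bar\psi\varphi$ does not depend on the frame, and its real part is the scalar product. Let $\rho:\pi_1M\to\Sp$ be a homomorphism. We denote by $\mathbb S_\rho$ the real vector bundle of rank four whose sections are the spinor fields on the universal cover with
\[
\psi(ax)=\psi(x)\rho(a)^{-1},\qquad a\in\pi_1M .
\]
Its complexification is the usual spinor bundle twisted by a flat unitary bundle of rank two. Its Dirac operator is denoted by $D$. If $g$ is flat, a parallel spinor on the universal cover is a section of $\mathbb S_\rho$ for some $\rho$. Conversely, $g$ is flat if some $\mathbb S_\rho$ has a nonzero parallel section, because $\HH$ has no zero divisors.

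Let $\bS_\rho$ be the restriction of $\mathbb S_\rho$ to a boundary component. We equip it with the intrinsic spin connection $\nabla^{\bS}$, for which multiplication by $\nu$ is parallel. In an orthonormal frame with $e_1e_2=\nu$, the boundary Dirac operator satisfies
\begin{equation}\label{dirac}
\bD=\sum_ie_i\nu\nabla^{\bS}_{e_i}=e_1\nabla^{\bS}_{e_2}-e_2\nabla^{\bS}_{e_1},
\qquad
\nu\bD=\sum_ie_i\nabla^{\bS}_{e_i}.
\end{equation}
It is self-adjoint and anticommutes with $\nu$, so its spectrum is symmetric. It depends only on the metric of the surface, its spin structure and $\rho$. The restriction of a parallel section satisfies $\bD\Psi=H\Psi$. The spinorial Reilly formula \cite{HMZ}, which a flat twist does not affect, is
\begin{equation}\label{sreilly}
\int_M\Big(|\nabla\Psi|^2-|D\Psi|^2+\frac R4|\Psi|^2\Big)dv=\int_{\partial M}\big(\langle\bD\Psi,\Psi\rangle-H|\Psi|^2\big)ds .
\end{equation}
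By the conformal covariance of $\bD$,
\begin{equation}\label{conf}
\bD_{\m_g}\psi=\mu\psi\quad\Longleftrightarrow\quad\bD_\sigma\Phi=\mu H\Phi,\qquad\text{where }\Phi=H^{1/2}\psi .
\end{equation}

\medskip
{\bf Convention:} From now on $V$ is an oriented handlebody, possibly a ball, with a fixed spin structure. We put $\Sigma=\partial V$ and $\pi=\pi_1V$, which is a free group. The universal cover is $\widetilde V$. Its boundary $\widehat\Sigma$ is connected, because $\pi_1\Sigma\to\pi$ is onto. We fix $\chi\in C_c^\infty(\widetilde V)$ with $\sum_{a\in\pi}\chi(a^{-1}x)=1$.\\

For a metric $\m$ on $\Sigma$, define
\[
\Lambda(\m):=\inf_{\rho\in\operatorname{Hom}(\pi,\Sp)}\ \inf_{0\neq\psi\in\Gamma(\bS_\rho)}\frac{\|\bD_\m\psi\|_{L^2}}{\|\psi\|_{L^2}} .
\]
When $V$ is a ball, this is the first nonnegative Dirac eigenvalue of $(\mathbb S^2,\m)$. A \emph{ground state} of $\m$ is a pair $(\rho,\psi)$ with $\bD_\m\psi=\Lambda(\m)\psi$ and $\|\psi\|_{L^2}=1$.

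To compare different bundles, let $\rho'$ be close to $\rho$ and put
\begin{equation}\label{gauge}
q_{\rho'}:=Q/|Q|,\qquad Q(x):=\sum_{a\in\pi}\chi(a^{-1}x)\,\rho'(a)\rho(a)^{-1}.
\end{equation}
Then $q_{\rho'}(ax)=\rho'(a)q_{\rho'}(x)\rho(a)^{-1}$, so $\psi\mapsto\psi q_{\rho'}^{-1}$ is an isometry from $\bS_\rho$ to $\bS_{\rho'}$. Under this identification, the coefficients of $\bD$ depend continuously on $(\m,\rho')$. The space $\operatorname{Hom}(\pi,\Sp)$ is compact, so elliptic theory gives the following facts.
\begin{itemize}
\item Ground states exist and $\Lambda$ is continuous.
\item If $\m_k\to\m$, then ground states of $\m_k$ subconverge smoothly to a ground state of $\m$.
\item $\Lambda(c^2\m)=\Lambda(\m)/c$, and the condition $\Lambda(\m)>0$ is conformally invariant.
\end{itemize}

We finally recall the spinor representation of surfaces \cite{Fr,KPP}. If $\bD_\m\psi=\mu\psi$, define a one-form on $\widehat\Sigma$ with values in $\im\HH=\R^3$ by
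\[
\omega(X):=\bar\psi X\psi .
\]
It is equivariant for the rotations $\operatorname{Ad}\rho$. We have $(\nabla_X\omega)(Y)=2\im(\bar\psi Y\nabla^{\bS}_X\psi)$, so (\ref{dirac}) gives
\[
d\omega(e_1,e_2)=-2\im(\bar\psi\bD\psi)=0,\qquad \operatorname{div}_\m\omega=2\mu\,\bar\psi\nu\psi .
\]
Where $\psi\neq0$, a local primitive $F$ of $\omega$ is therefore a conformal immersion. Its induced metric, unit normal and mean curvature are
\begin{equation}\label{weier}
\sigma_F=|\psi|^4\m,\qquad n_F=|\psi|^{-2}\bar\psi\nu\psi,\qquad H_F=\mu|\psi|^{-2}.
\end{equation}
In particular $H_F^2\sigma_F=\mu^2\m$.


\section{Flat domains}

A \emph{flat model} of a metric $\m$ on $\Sigma$ is a flat mean convex metric $g$ on $V$ such that $\m_g=\lambda^2\m$ for some constant $\lambda>0$. Let $\mathcal F$ be the set of metrics that have a flat model, and let $\mathcal U$ be the open set $\{\m:\Lambda(\m)>0\}$. The result of this section is:

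\begin{theorem}\label{flat}
Let $V$ be a handlebody.
\begin{enumerate}
\item If $\m$ has a flat model, then $\lambda=\Lambda(\m)$. The model is unique up to scaling and diffeomorphisms of $V$ that fix $\Sigma$ pointwise.
\item The set $\mathcal F$ is open and closed in $\mathcal U$.
\item If $V$ is a ball or a solid torus, then every metric on $\Sigma$ has a flat model.
\end{enumerate}
\end{theorem}

The proof needs four lemmas. The first is Theorem 1 of \cite{Ra} with a flat twist, and we reproduce its argument.

\begin{lemma}\label{twist}
Let $(M^3,g)$ be compact, connected, spin and mean convex, with $R\geq0$. Let $S$ be a boundary component and let $\rho:\pi_1M\to\Sp$ be a homomorphism. If a nonzero section $\psi$ of $\bS_\rho$ over $S$ satisfies $\bD_{\m_g}\psi=\mu\psi$, then $|\mu|\geq1$. If $\mu=1$, then $H^{1/2}\psi$ extends to a parallel section of $\mathbb S_\rho$, the metric $g$ is flat, and $\partial M=S$.
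\end{lemma}

{\it Proof:} Complexify the bundle and write $\varphi^\pm=\frac12(1\pm\sqrt{-1}\,\nu)\varphi$ along the boundary. The operator $\bD$ exchanges these two components. Put $\Phi=H^{1/2}\psi$. Since $\Phi$ is real, $|\Phi^+|=|\Phi^-|$. By (\ref{conf}), $\bD\Phi^+=\mu H\Phi^-$.

There is a smooth $\Psi$ with $D\Psi=0$, with $\Psi^+=\Phi^+$ on $S$, and with $\Psi^+=0$ on the other boundary components; see \cite{Ra,Ba}. The proof uses only ellipticity, Green's formula and unique continuation, so it applies to the twisted operator. We have
\[
\int_{\partial M}\langle\bD\Psi,\Psi\rangle\,ds=2\re\int_{\partial M}\langle\bD\Psi^+,\Psi^-\rangle\,ds=2\mu\re\int_SH\langle\Phi^-,\Psi^-\rangle\,ds .
\]
Hence (\ref{sreilly}) becomes
\begin{multline*}
\int_M\Big(|\nabla\Psi|^2+\frac R4|\Psi|^2\Big)dv+\int_SH|\Psi^--\mu\Phi^-|^2ds+\int_{\partial M\setminus S}H|\Psi|^2ds\\
=\frac{\mu^2-1}{2}\int_SH|\Phi|^2ds .
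\end{multline*}
Thus $|\mu|\geq1$. If $\mu=1$, then $\Psi$ is parallel and equals $\Phi$ on $S$. It is therefore real and nowhere zero. It also vanishes on $\partial M\setminus S$, so this set is empty.
\hfill$\square$\\

The second lemma removes the periods along compressible loops.

\begin{lemma}\label{periods}
Let $\m\in\mathcal U$ and let $(\rho,\psi)$ be a ground state. Then $\omega=dF$ for a map $F:\widehat\Sigma\to\R^3$. This map is equivariant under a homomorphism $\theta$ from $\pi$ to the group of rigid motions, with linear part $\operatorname{Ad}\rho$.
\end{lemma}

{\it Proof:} Let $E$ be the flat Euclidean bundle on $V$ defined by $\operatorname{Ad}\rho$. Since $\pi$ is free, every cocycle $z:\pi\to\R^3$ has the form $\dot\rho_0\rho^{-1}$ for a smooth path of homomorphisms $\rho_t$ with $\rho_0=\rho$. Let $q_t=q_{\rho_t}$ be given by (\ref{gauge}). Then $\dot q_0=\sum_a\chi(a^{-1}\cdot)z(a)$, and $\alpha:=d\dot q_0$ is a closed $E$-valued form representing the class of $z$. Every class in $H^1(V;E)$ arises in this way.

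The section $\psi_t=\psi q_t^{-1}$ of $\bS_{\rho_t}$ has norm one. Writing $\Lambda=\Lambda(\m)$ and using (\ref{dirac}),
\[
(\bD\psi_t)q_t=\Lambda\psi-t\big(e_1\psi\,\alpha(e_2)-e_2\psi\,\alpha(e_1)\big)+O(t^2).
\]
By the definition of $\Lambda$, the function $\|\bD\psi_t\|^2_{L^2}$ has a minimum at $t=0$. Hence
\[
0=\frac{d}{dt}\Big|_{t=0}\|\bD\psi_t\|^2_{L^2}=2\Lambda\int_\Sigma\langle\omega\wedge\alpha\rangle .
\]
Now consider the exact sequence
\[
H^1(V;E)\longrightarrow H^1(\Sigma;E)\longrightarrow H^2(V,\Sigma;E)\cong H^1(V;E)^* .
\]
Up to sign, the second map sends $[\omega]$ to the functional $[\alpha]\mapsto\int_\Sigma\langle\omega\wedge\alpha\rangle$, which vanishes because $\Lambda>0$. So $\omega$ extends to a closed $E$-valued form on $V$. A primitive of this form on $\widetilde V$ is equivariant under rigid motions, and $F$ is its restriction to $\widehat\Sigma$.
\hfill$\square$\\

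These two lemmas tie ground states to models. Suppose $g$ is a flat model of $\m$. Lemma~\ref{twist} gives $\Lambda(\m_g)\geq1$, and a parallel spinor on $\widetilde V$ gives $\Lambda(\m_g)\leq1$. Therefore $\lambda=\Lambda(\m)$, and $\mathcal F\subset\mathcal U$.

Now let $(\rho,\psi)$ be \emph{any} ground state of $\m$. By Lemma~\ref{twist}, $H^{1/2}\psi$ extends to a parallel section $\Psi$ of $\mathbb S_\rho$. The parallel form $X\mapsto\bar\Psi X\Psi$ is a homothety on each tangent space. Its restriction to $\widehat\Sigma$ is a positive constant multiple of $\omega$. Integrating it, we obtain:
\begin{equation}\label{extension}
\parbox{0.85\textwidth}{after rescaling $g$, the map $F$ extends to a $\theta$-equivariant local isometry $\dev:(\widetilde V,g)\to\R^3$ with $d\dev(\nu)=n_F$.}
\end{equation}
We say that such a model is \emph{normalized} by the ground state. Its boundary metric and second fundamental form are those of $F$.

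The third lemma is the classical argument of Frankel and Lawson \cite{La}. By a \emph{chord} we mean a geodesic segment of positive length that meets the boundary exactly at its end points.

\begin{lemma}\label{chord}
Let $g$ be a flat mean convex metric on $V$.
\begin{enumerate}
\item A chord that is orthogonal to the boundary at its initial point is a limit of strictly shorter chords.
\item If all principal curvatures satisfy $|\kappa_i|\leq C$, then the normal exponential map embeds $\Sigma\times[0,1/C)$.
\item Every point lies within distance $1/\min H$ of $\Sigma$.
\end{enumerate}
\end{lemma}

{\it Proof:} (1) Attach a thin flat outer collar and develop a neighbourhood of the chord into $\R^3$. Let $p$ and $q$ be its end points. Suppose first that it is not orthogonal to the boundary at $q$. Then some boundary points near $q$ are closer to $p$. Join $p$ to such a point by a segment, and stop at the first return to the boundary. Suppose next that the chord is orthogonal at $q$. The lengths of the parallel chords define a function on $T_p\Sigma$, whose Laplacian at the origin is $-2H(p)-2H(q)<0$. So the origin is not a local minimum.

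(2) Let $r$ be the largest width for which $\Sigma\times[0,r)$ embeds, and suppose $r<1/C$. There are no focal points up to distance $r$. Hence the normal geodesics from two distinct points $p,q$ meet at time $r$, at a point $x$. Near $x$, let $t_p$ and $t_q$ be the smooth distance functions to the boundary near $p$ and near $q$. The sets $\{t_p<r\}$ and $\{t_q<r\}$ are disjoint. So the two geodesics meet head on and form a chord of length $2r$. By (1) there is a shorter chord nearby. Its midpoint lies in both sets, a contradiction.

(3) A shortest segment to $\Sigma$ has no focal point in its interior, and the larger principal curvature is at least $H$.
\hfill$\square$\\

The last lemma is the main estimate. It excludes branch points in the limit.

\begin{lemma}\label{zeros}
Let $\m_k\in\mathcal F$ converge to $\m\in\mathcal U$, and let ground states $(\rho_k,\psi_k)$ of $\m_k$ converge to $(\rho,\psi)$. Then $\psi$ has no zeros.
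\end{lemma}

{\it Proof:} Let $g_k$ be a flat model of $\m_k$, normalized by $(\rho_k,\psi_k)$. By (\ref{weier}), its boundary data are
\[
\sigma_k=|\psi_k|^4\m_k,\qquad H_k=\Lambda(\m_k)|\psi_k|^{-2}.
\]
On compact subsets of $\{\psi\neq0\}$, the metrics $\sigma_k$ and the second fundamental forms $A_k$ converge smoothly, and $H_k$ has a positive limit.

Suppose $\psi(p)=0$. In a conformal coordinate and a local trivialization, the vector $w=(\psi^+,\overline{\psi^-})$ satisfies $|\bar\partial w|\leq C|w|$. By Carleman's similarity principle, the zeros of $\psi$ are isolated. Choose a disc around $p$ containing no other zero. On this disc, choose $\m_k$-holomorphic coordinates $z_k$ converging to an $\m$-holomorphic coordinate $z$ with $z(p)=0$. Let $\zeta$ be a cut-off function supported in the disc and equal to one on a smaller disc $B$ around $p$.

We apply (\ref{reilly}) on $(V,g_k)$ to the two functions $f_1=\zeta\re z_k$ and $f_2=\zeta\im z_k$, and add the inequalities. The boundary integrands are uniformly bounded outside $B$, because there they are supported in a fixed compact subset of $\{\psi\neq0\}$. On $B$, both functions are harmonic, and their gradients are orthogonal and of equal length. Hence on $B$
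\[
A_k(\nabla f_1,\nabla f_1)+A_k(\nabla f_2,\nabla f_2)=2H_k|\nabla f_1|^2_{\sigma_k}.
\]
The measure $|\nabla f_1|^2ds$ is conformally invariant, so we obtain
\[
2\Lambda(\m_k)\int_B|\psi_k|^{-2}\,|d\re z_k|^2_{\m_k}\,ds_{\m_k}\leq C
\]
with $C$ independent of $k$. Since $\Lambda(\m_k)\to\Lambda(\m)>0$, Fatou's lemma shows that $|\psi|^{-2}$ is integrable near $p$. This is impossible, because $|\psi|\leq C|z|$.
\hfill$\square$\\

{\it Proof of Theorem~\ref{flat}:} We have already shown that $\lambda=\Lambda(\m)$ and $\mathcal F\subset\mathcal U$.

\smallskip
{\it Uniqueness.} Let $g_1,g_2$ be flat models of $\m$, normalized by the same ground state. Write $\widetilde V_i=(\widetilde V,g_i)$, and let $\dev_i$ be the maps given by (\ref{extension}). Consider
\[
P:=\{(x_1,x_2)\in\widetilde V_1\times\widetilde V_2:\ \dev_1(x_1)=\dev_2(x_2)\},
\]
with the diagonal action of $\pi$. It contains the diagonal copy of $\widehat\Sigma$. The maps $\dev_i$ have the same boundary values and the same inward normal. So near this copy, $P$ is a collar that projects isometrically to both factors. Let $Z\subset P$ be the set of points outside the diagonal $\widehat\Sigma$ that have at least one coordinate on the boundary. It is closed and $\pi$-invariant.

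We claim that no rectifiable path in $P$ joins $\widehat\Sigma$ to $Z$. Otherwise there is a shortest one, because $\widehat\Sigma/\pi$ is compact. Between its end points, both of its coordinates are interior points. It is therefore a straight segment, orthogonal to $\widehat\Sigma$ at its initial point. One of its coordinates, say the first, is a chord. Choose a nearby shorter chord of $\widetilde V_1$, using Lemma~\ref{chord}. Lift it to $P$, and stop when either coordinate returns to the boundary. This happens near the end of the original path, and hence at a point of $Z$. We have found a shorter path, which proves the claim.

Let $W$ be the set of points of $P$ that can be joined to $\widehat\Sigma$ by a rectifiable path. It is connected and $\pi$-invariant. By the claim, it is a flat manifold with boundary $\widehat\Sigma$, and both projections $W\to\widetilde V_i$ are local isometries along which rectifiable paths lift. They are coverings, and hence isometries. Their composition descends to an isometry $(V,g_1)\to(V,g_2)$ that fixes $\Sigma$.

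\smallskip
{\it Openness.} Let $\m\in\mathcal F$ and $\m_k\to\m$. It suffices to show that a subsequence lies in $\mathcal F$. We may assume that $\m_k\in\mathcal U$ and that ground states $(\rho_k,\psi_k)$ converge to a ground state $(\rho,\psi)$ of $\m$. Normalize the maps of Lemma~\ref{periods} to vanish at a base point. Then $F_k\to F$ and $\theta_k\to\theta$. Let $\dev$ be the extension of $F$ given by (\ref{extension}), and put
\[
G_k(x):=\sum_{a\in\pi}\chi(a^{-1}x)\,\theta_k(a)\dev(a^{-1}x).
\]
This affine combination is $\theta_k$-equivariant and converges to $\dev$. On $\widehat\Sigma$, the difference $F_k-G_k$ is $\operatorname{Ad}\rho_k$-equivariant and tends to zero. Extend it to $\widetilde V$ using a fixed invariant collar and cut-off function, and add it to $G_k$. We obtain $\theta_k$-equivariant maps $\dev_k\to\dev$ that extend $F_k$.

For large $k$, the map $\dev_k$ is a local diffeomorphism. The pull-back of the Euclidean metric then descends to a flat metric on $V$. By continuity its inward normal corresponds to $n_{F_k}$, and by (\ref{weier}) it is a flat model of $\m_k$.

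\smallskip
{\it Closedness.} Let $\m_k\in\mathcal F$ converge to $\m\in\mathcal U$. Pass to a subsequence with convergent ground states, and let $g_k$ be the normalized models. By Lemma~\ref{zeros}, the data $(\sigma_k,A_k)$ converge smoothly on all of $\Sigma$ to a pair $(\sigma,A)$, with $H>0$ and $H^2\sigma=\Lambda(\m)^2\m$.

Choose $r>0$ with $4r|A_k|\leq1$ for all $k$. By Lemma~\ref{chord}, $(V,g_k)$ contains the collar $\Sigma\times[0,2r]$ with the metric
\[
dt^2+\sigma_k\big((1-tA_k)\,\cdot\,,(1-tA_k)\,\cdot\,\big).
\]
The same formula for $-2r\leq t\leq0$ defines a flat outer collar, which we attach. These two-sided collars converge smoothly. By Lemma~\ref{chord} again, the diameters of $(V,g_k)$ are bounded.

If $x,x'\in V$ and $d(x,x')\leq r/2$, the Bishop--Gromov inequality in the enlarged manifold gives
\[
\vol B(x,r/2)\geq\tfrac18\vol B(x,r)\geq\tfrac18\vol B(x',r/2).
\]
Applying this along a chain of boundedly many points starting on $\Sigma$, we get a uniform lower bound for $\vol B(x,r/2)$ at all $x\in V$. The injectivity radii at these points are then uniformly bounded below \cite{CGT}. By Cheeger--Gromov compactness, a subsequence converges smoothly, on a neighbourhood of $V$, to a flat manifold containing the limit collar. The collar metrics already converge, so the diffeomorphisms realizing this convergence can be taken to be the identity near $\Sigma$. We obtain a flat metric on $V$ with boundary data $(\sigma,A)$. It is a flat model of $\m$.

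\smallskip
{\it The ball and the solid torus.} The space of metrics on $\Sigma$ is convex. The set $\mathcal F$ is not empty, since the round ball and $\mathbb D^2\times\mathbb S^1$ are flat and mean convex. By (2), it remains to show that $\Lambda(\m)>0$ for every $\m$. This condition is conformally invariant. On the sphere it follows from the Lichnerowicz formula for a round metric. On the torus we may take $\m$ flat, so that harmonic sections of $\bS_\rho$ are parallel. A closed geodesic in the class of the meridian bounds a disc in $V$. Along it, $\rho$ is trivial and the spin holonomy is $-1$. So there is no nonzero parallel section.
\hfill$\square$\\

The case of the ball has a purely intrinsic consequence.

\begin{corollary}\label{courant}
For every Riemannian metric on $\mathbb S^2$, the first positive eigenvalue of the Dirac operator has complex multiplicity exactly two. Its nonzero eigenspinors vanish nowhere.
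\end{corollary}

{\it Proof:} Take a flat model on the ball. By Lemma~\ref{twist} and (\ref{conf}), the first eigenspinors are exactly the restrictions of its parallel spinors, multiplied by $H^{-1/2}$. The parallel spinors form a quaternionic line, and each has constant length.
\hfill$\square$\\

Let $\mathcal A$ be the space of immersions $\mathbb S^2\to\R^3$ that extend to orientation-preserving immersions of the ball with mean convex boundary, modulo orientation-preserving similarities. For embedded mean convex spheres, path-connectedness of the moduli space was proved by mean curvature flow in \cite{BHH}. For immersed balls we get:

\begin{corollary}
The map $F\mapsto H_F^2\sigma_F$ is a homeomorphism from $\mathcal A$ onto the space of metrics on $\mathbb S^2$ whose first positive Dirac eigenvalue is $1$. In particular, $\mathcal A$ is contractible.
\end{corollary}

{\it Proof:} A flat metric on the ball is induced by an orientation-preserving immersion into $\R^3$, unique up to a rigid motion. So the map is a continuous bijection by Theorem~\ref{flat}. By (\ref{extension}), its inverse sends $\m$ to the class of the immersion defined by any ground state. The inverse is continuous because ground states subconverge. Finally, $\m\mapsto\Lambda(\m)^2\m$ retracts the convex set of all metrics onto $\{\Lambda=1\}$.
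\hfill$\square$


\section{Domains with nonnegative scalar curvature}

We now turn to the result announced in the introduction.

\begin{theorem}\label{main}
Let $(M^3,g)$ be a compact connected orientable Riemannian manifold with nonnegative scalar curvature and mean convex boundary, and let $\Sigma$ be a boundary component. Then there exist a handlebody $V$ with $\partial V=\Sigma$, a flat mean convex metric $g_0$ on $V$ and a constant $\lambda\geq1$ such that
\[
\ker(\pi_1\Sigma\to\pi_1V)=\ker(\pi_1\Sigma\to\pi_1M)
\qquad\text{and}\qquad
H_0^2\sigma_0=\lambda^2H^2\sigma .
\]
The constant $\lambda$ is unique, and $(V,g_0)$ is unique up to scaling and isometries that fix $\Sigma$. Moreover, $\lambda=1$ if and only if $g$ is flat, and in that case $\partial M=\Sigma$.
\end{theorem}

Let $\mathcal M$ be the space of metrics on $M$ with $R>0$ and $H>0$. Besides Theorem~\ref{flat}, we use the following result.

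\begin{thmCL}
Let $M^3$ be compact, connected and orientable, with nonempty boundary, and suppose $\mathcal M\neq\emptyset$. Then $M$ is an interior connected sum of handlebodies, spherical space forms and copies of $\mathbb S^2\times\mathbb S^1$. Moreover, $\mathcal M/\mathrm{Diff}(M)$ is path-connected.
\end{thmCL}

{\it Proof of Theorem~\ref{main}:} Solve $\Delta v=-1$ with $v=0$ on $\partial M$. For small $\varepsilon>0$, the metric $g_\varepsilon=(1+\varepsilon v)^4g$ lies in $\mathcal M$. So the theorem of Carlotto and Li applies, and each boundary component $\Sigma$ bounds a handlebody summand $V$.

The group $\pi_1V$ is a free factor of $\pi_1M$, so the two kernels in the statement agree. By Dehn's lemma, a diffeomorphism between the boundaries of two handlebodies that matches these kernels extends to the handlebodies. Hence $V$ is determined by $M$ and $\Sigma$, and the uniqueness assertions follow from Theorem~\ref{flat}.

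Fix a spin structure on $M$, and give $V$ the induced one. Every homomorphism $\pi_1V\to\Sp$ extends to $\pi_1M$. Lemma~\ref{twist} therefore gives
\begin{equation}\label{lower}
\Lambda(\m_{g'}|_\Sigma)\geq1
\end{equation}
for every mean convex metric $g'$ on $M$ with nonnegative scalar curvature.

Let $\mathcal M_0\subset\mathcal M$ be the set of metrics whose mean curvature metric has a flat model on the corresponding handlebody, for every boundary component. It is invariant under $\mathrm{Diff}(M)$, by the extension property above. It is open and closed in $\mathcal M$, by (\ref{lower}) and Theorem~\ref{flat}.

It is also nonempty. Each handlebody embeds in $\R^3$ with mean convex boundary \cite{LM}. The conformal perturbation above makes its scalar curvature positive. If $\varepsilon$ is small, the mean curvature metric stays in the open set $\mathcal F$. Interior connected sums \cite{GL} with one another and with the closed summands then give a metric in $\mathcal M_0$.

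Since $\mathcal M/\mathrm{Diff}(M)$ is connected, we conclude that $\mathcal M_0=\mathcal M$. In particular $\m_{g_\varepsilon}|_\Sigma\in\mathcal F$. The limit $\m_g|_\Sigma$ lies in $\mathcal U$ by (\ref{lower}), so it lies in $\mathcal F$ by Theorem~\ref{flat}. This gives $g_0$, with $\lambda=\Lambda(\m_g|_\Sigma)\geq1$.

If $\lambda=1$, Lemma~\ref{twist} applied to a ground state shows that $g$ is flat and that $\partial M=\Sigma$. Conversely, if $g$ is flat, a parallel spinor on the universal cover gives the eigenvalue $1$ on $\Sigma$ for some $\rho$. Then $\lambda\leq1$.
\hfill$\square$\\

\begin{remark}
The number $\sqrt{|\Sigma|/16\pi}\,(1-\lambda^{-2})$ is a quasi-local mass with a canonical flat reference, defined in every genus. Under the assumptions of Theorem~\ref{main}, it is nonnegative and vanishes exactly on flat manifolds. A centred sphere of area radius $r$ in the Schwarzschild metric of mass $m$ has $\lambda^{-2}=1-2m/r$, so the formula returns $m$.
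\end{remark}

Theorem~\ref{main} reduces the fill-in problem for mean curvature metrics to the flat case. Here a \emph{fill-in} of $(\Sigma,\m)$ is a compact orientable mean convex three-manifold $(M,g)$ with $R\geq0$, $\partial M=\Sigma$ and $\m_g=\m$.

\begin{corollary}
A metric $\m$ on a closed connected oriented surface has a fill-in if and only if it has a flat model with $\lambda\geq1$ on some handlebody. A metric on $\mathbb S^2$ has a fill-in if and only if its first positive Dirac eigenvalue is at least $1$.
\end{corollary}

{\it Proof:} Necessity is Theorem~\ref{main}. Conversely, let $g_0$ be a flat model. If $\lambda=1$ it is a fill-in, so assume $\lambda>1$. Let $t$ be the distance to $\Sigma$. Extend the function $f=\frac12(1-\lambda^{-1})H_0>0$ constantly along the normal geodesics.

For small $\delta>0$, define $\varphi$ by $\varphi(0)=0$, by $\varphi'(s)=\exp\big(\delta^{-1}-(\delta-s)^{-1}\big)$ for $s<\delta$, and by $\varphi'(s)=0$ for $s\geq\delta$. The function $w=1+\varphi(ft)$ is constant outside a thin collar, and so extends smoothly to the handlebody. Since $\varphi''\leq-\delta^{-2}\varphi'$, it is superharmonic when $\delta$ is small. The metric $w^4g_0$ then has $R\geq0$. Its boundary metric is $\sigma_0$ and its mean curvature is $H_0-2f=H_0/\lambda$. So it is a fill-in of $\m$. The statement for $\mathbb S^2$ follows from Theorem~\ref{flat}.
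\hfill$\square$\\

The flat model also lets us apply Ricci curvature arguments under a scalar curvature hypothesis. Miao and Wang \cite{MW} used (\ref{reilly}) to compare a manifold of nonnegative Ricci curvature with an isometric embedding of its boundary in any codimension. For scalar curvature, the theorem of \cite{Ra} requires codimension one and a matching of the two spin structures. In dimension three we can drop both conditions. We also answer, for Euclidean targets, the question in \cite{Ra} of whether the immersion extends to the domain.

\begin{corollary}
Let $(M^3,g)$ and $\Sigma$ be as in Theorem~\ref{main}. Let $F:(\Sigma,\sigma)\to\R^N$ be an isometric immersion, with $N\geq3$ and mean curvature vector $\vec H=\frac12\Delta F$. If $H\geq|\vec H|$ on $\Sigma$, then $\partial M=\Sigma$, and $F$ extends to an isometric immersion of $M$ into a three-dimensional affine subspace of $\R^N$.
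\end{corollary}

{\it Proof:} Let $(V,g_0)$ be the flat model, and write $\sigma_0=e^{2\phi}\sigma$, so that $H_0=\lambda e^{-\phi}H$. The components $F^j$ of $F$ satisfy
\[
\sum_jA_0(\nabla F^j,\nabla F^j)=2e^{-2\phi}H_0,\qquad \Delta_{\sigma_0}F=2e^{-2\phi}\vec H,
\]
where the gradients are taken for $\sigma_0$. Summing (\ref{reilly}) on $(V,g_0)$ over these components gives
\begin{equation}\label{codim}
\lambda^2\int_\Sigma e^{-\phi}H\,ds_\sigma\leq\int_\Sigma e^{-\phi}\frac{|\vec H|^2}{H}\,ds_\sigma .
\end{equation}
Hence $\lambda\leq1$. By Theorem~\ref{main}, $g$ is flat and $\partial M=\Sigma$.

We now apply (\ref{reilly}) on $(M,g)$ itself. It shows that the harmonic extension $u$ of $F$ has $\nabla^2u=0$. So $u$ maps into an affine subspace of dimension at most three. The tensor $\sum_jdu^j\otimes du^j-g$ is parallel and vanishes on every tangent plane of $\Sigma$. A nonzero quadratic form on $\R^3$ vanishes on at most two planes. Since $H>0$, the tangent planes of $\Sigma$ are not locally parallel. The tensor is therefore zero, and $u$ is an isometric immersion.
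\hfill$\square$\\

\begin{remark}
The same computation applies to the flat model of an arbitrary metric $\sigma$ on $\mathbb S^2$, with $H$ replaced by $1$ in (\ref{codim}). It shows that the first Dirac eigenvalue of $\sigma$ is at most $\max|\vec H|$, for every isometric immersion into a Euclidean space of any dimension.
\end{remark}

\begin{remark}
Our results have the following limits. They concern dimension three. They prescribe $H^2\sigma$, so they do not solve the fill-in problem in which $\sigma$ and $H$ are given separately. The flat model is not claimed to embed in $\R^3$, and in positive genus it may have holonomy. In genus at least two, we do not know whether $\mathcal F$ is all of $\mathcal U$, although Theorem~\ref{main} shows that it contains every metric coming from nonnegative scalar curvature.
\end{remark}


\begin{thebibliography}{99}

\bibitem{Am} B. Ammann, \emph{The smallest Dirac eigenvalue in a spin-conformal class and cmc immersions}, Comm. Anal. Geom. 17 (2009).

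\bibitem{An} M. T. Anderson, \emph{Conformal immersions of prescribed mean curvature in $\R^3$}, Nonlinear Anal. 114 (2015).

\bibitem{An2} M. T. Anderson, \emph{Alexandrov immersions, holonomy and minimal surfaces in $S^3$}, preprint.

\bibitem{Ba} C. B\"ar, \emph{Upper bound for the total mean curvature of spin fill-ins}, arXiv:2601.06713.

\bibitem{BHH} R. Buzano, R. Haslhofer, O. Hershkovits, \emph{The moduli space of two-convex embedded spheres}, J. Differential Geom. 118 (2021).

\bibitem{CL} A. Carlotto, C. Li, \emph{Constrained deformations of positive scalar curvature metrics}, J. Differential Geom. 126 (2024).

\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem{FHH} G. Frenck, B. Hanke, S. Hirsch, \emph{Surgery and total mean curvature}, arXiv:2601.10617.

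\bibitem{Fr} T. Friedrich, \emph{On the spinor representation of surfaces in Euclidean $3$-space}, J. Geom. Phys. 28 (1998).

\bibitem{GL} M. Gromov, H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem{HW} F. Hang, X. Wang, \emph{Vanishing sectional curvature on the boundary and a conjecture of Schroeder and Strake}, Pacific J. Math. 232 (2007).

\bibitem{HM} O. Hijazi, S. Montiel, \emph{A holographic principle for the existence of parallel spinor fields and an inequality of Shi--Tam type}, Asian J. Math. 18 (2014).

\bibitem{HMZ} O. Hijazi, S. Montiel, X. Zhang, \emph{Dirac operator on embedded hypersurfaces}, Math. Res. Lett. 8 (2001).

\bibitem{Ka} G. Kamberov, \emph{Prescribing mean curvature: existence and uniqueness problems}, Electron. Res. Announc. Amer. Math. Soc. 4 (1998).

\bibitem{KPP} G. Kamberov, F. Pedit, U. Pinkall, \emph{Bonnet pairs and isothermic surfaces}, Duke Math. J. 92 (1998).

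\bibitem{La} H. B. Lawson, \emph{The unknottedness of minimal embeddings}, Invent. Math. 11 (1970).

\bibitem{LM} H. B. Lawson, M.-L. Michelsohn, \emph{Embedding and surrounding with positive mean curvature}, Invent. Math. 77 (1984).

\bibitem{Mi} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002).

\bibitem{MW} P. Miao, X. Wang, \emph{Boundary effect of Ricci curvature}, J. Differential Geom. 103 (2016).

\bibitem{Ni} L. Nirenberg, \emph{The Weyl and Minkowski problems in differential geometry in the large}, Comm. Pure Appl. Math. 6 (1953).

\bibitem{Ra} S. Raulot, \emph{Rigidity of compact Riemannian spin manifolds with boundary}, Lett. Math. Phys. 86 (2008).

\bibitem{Re} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977).

\bibitem{SS} V. Schroeder, M. Strake, \emph{Rigidity of convex domains in manifolds with nonnegative Ricci and sectional curvature}, Comment. Math. Helv. 64 (1989).

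\bibitem{ST} Y. Shi, L.-F. Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. 62 (2002).

\bibitem{WWXZ} G. Wang, J. Wang, Z. Xie, B. Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

\bibitem{Wi} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).

\end{thebibliography}

\end{document}
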